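\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Volumes and slopes of fibred K-semistable Fano varieties}
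\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the anticanonical volume of a fibred K-semistable log Fano pair is at most that of the product of the fibre and the base. The underlying estimate also applies to rational fibrations. It gives an algebraic proof that the tangent sheaf and the canonical extension of a K-semistable Fano variety are slope semistable, as asked by Xu and Zhuang \cite{XZ2}.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper gives two sharp numerical constraints which K-semistability imposes on the fibrations of a Fano variety. We begin by fixing the terminology.

We work over $\C$. A \emph{log Fano pair} $(X,\Delta)$ is a projective klt pair, with $\Delta$ an effective $\Q$-divisor, such that $L:=-(K_X+\Delta)$ is ample. We write $n=\dim X$, denote the stability threshold by $\delta(X,\Delta)$, and put
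$$\theta:=\min\{1,\delta(X,\Delta)\}>0.$$
The pair is K-semistable exactly when $\theta=1$. The slope of a torsion-free sheaf $\cG$ on $X$ is $\mu(\cG)=c_1(\cG)\cdot L^{n-1}/\rk\cG$. When $\Delta=0$, the class $c_1(X)$ defines on $X_{\rm reg}$ the \emph{canonical extension}
$$0\to\Omega_X\to\cE\to\cO_X\to0,$$
which we extend reflexively to $X$.

If $X$ is a K-semistable Fano variety, then $T_X$ and $\cE$ are slope semistable. This goes back to Tian \cite{Ti} for K\"ahler--Einstein manifolds, and was extended by Li \cite{Li} and by Druel--Guenancia--P\u aun \cite{DGP}. It is now a working tool in the study of K-moduli, see for instance \cite{LiuXu}. Although the hypothesis and the conclusion are algebraic, these proofs go through (twisted) K\"ahler--Einstein metrics. Finding an algebraic proof is a folklore question, recorded by Xu and Zhuang as Problems 12(1) and 13 of \cite{XZ2}.

A destabilizing subsheaf of $T_X$ is tangent to a rational fibration, so the question is really one about fibrations. Over a curve, fibrations can be studied through the Harder--Narasimhan filtrations of direct images, as in the work of Codogni--Patakfalvi \cite{CP} and Xu--Zhuang \cite{XZ1} on the CM line bundle. Here we deal with bases of any dimension, and with maps that have base points. For morphisms this leads to an inequality which, as far as we know, is new even for K\"ahler--Einstein manifolds.

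To state it, let $\pi:X\to Z$ be a surjective morphism with connected fibres onto a normal projective variety. For a prime divisor $\Gamma\subset X$ let $a_\Gamma$ be its coefficient in $\Delta$. If $\Gamma$ dominates a prime divisor $D\subset Z$, let $m_\Gamma$ be its multiplicity in $\pi^*D$. Set
$$B_Z:=\sum_D b_DD\geq0,\qquad b_D:=\max_{\pi(\Gamma)=D}\Big(1-\frac{1-a_\Gamma}{m_\Gamma}\Big).$$

\begin{theorem}\label{thm:volume}
Let $(X,\Delta)$ be a log Fano pair and let $\pi:X\to Z$ be as above, with general fibre $F$ and $0<q:=\dim Z<n$. Then
$$\theta^q\,L^n\leq\binom nq\,(L|_F)^{n-q}\,\vol(-K_Z-B_Z).$$
In particular, if $X$ is a K-semistable Fano variety, then
$$(-K_X)^n\leq\binom nq\,(-K_F)^{n-q}\,\vol(-K_Z).$$
\end{theorem}

Equality holds for products of K-semistable pairs. No stability is assumed for the fibres, and $\pi$ need not be flat. For $q=1$ and $B_Z=0$ the inequality follows from the valuative criterion applied to a general fibre. For projective bundles over surfaces it is Bogomolov's inequality (Section \ref{sec:examples}).

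Our second result concerns rational fibrations. A foliation $\cF\subset T_X$ is \emph{algebraically integrable} if it is the saturated subsheaf tangent to the fibres of a dominant rational map. We write $K_\cF=-c_1(\cF)$, and $\Delta^h$ for the part of $\Delta$ which dominates the target of that map.

\begin{theorem}\label{thm:slope}
Let $(X,\Delta)$ be a log Fano pair and let $\cF\subset T_X$ be an algebraically integrable foliation of rank $n-q$, where $0<q<n$. If $\mu_{\min}(\cF)\geq0$, then
$$(L+K_\cF+\Delta^h)\cdot L^{n-1}\geq\theta\,\frac qn\,L^n.$$
\end{theorem}

\begin{corollary}\label{cor:semistable}
Let $(X,\Delta)$ be a K-semistable log Fano pair.
\begin{enumerate}
\item Every nonzero subsheaf of $T_X(-\log\operatorname{Supp}\Delta)$ has slope at most $L^n/n$.
\item If $\Delta=0$, then $T_X$ and $\cE$ are semistable with respect to $-K_X$.
\end{enumerate}
\end{corollary}

The proofs use no metrics. They measure each section of $mL$ by its position in the Harder--Narasimhan filtration of a direct image on the base, and they follow this scheme:
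\begin{align*}
&\text{basis type divisors are klt}\\
&\quad\Longrightarrow\text{the average slope of a section is bounded above}\\
&\quad\Longrightarrow\text{the average vanishing order along a fibre is bounded above}\\
&\quad\Longrightarrow\text{there are few sections, and twisting creates many more.}
\end{align*}
The two conclusions in the last line give Theorems \ref{thm:volume} and \ref{thm:slope} respectively.

The first implication adapts the method of \cite{CP,XZ1}. The second is a Wronskian argument, related to the use of jets by Ran--Clemens \cite{RC}. The third is a count of initial terms, as in the theory of Okounkov bodies \cite{LM}. Finally, the polarization of the base is chosen through an extremal problem studied by Lehmann--Xiao \cite{LeX}.

\begin{remark}
The statement of Corollary \ref{cor:semistable}(2) is known from the analytic works quoted above. The contribution here is its algebraic proof, which settles Problem 12(1) and the semistable case of Problem 13 in \cite{XZ2}. We do not treat the polystable case of Problem 13, nor the splitting statement in Problem 12(2).
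\end{remark}

Section \ref{sec:prelim} collects the tools we need and proves a counting lemma on $\pr^q$. In Section \ref{sec:cover} we use a Galois covering of the base to construct one direct image which controls all the others, and we prove the main estimate. Theorem \ref{thm:volume} is deduced in Section \ref{sec:volume}, and Theorem \ref{thm:slope} in Section \ref{sec:slope}. Section \ref{sec:examples} contains the proof of Corollary \ref{cor:semistable} and some examples.

\section{Preliminaries}\label{sec:prelim}

A \emph{model} of a variety is a normal projective variety birational to it. We often denote a divisor and its pull-backs by the same letter. The following standard facts all have algebraic proofs.

\smallskip
\noindent\emph{Thresholds} \cite{FO,BJ,Xu}. An $m$-basis type divisor is $\frac1{mh}\sum_i\operatorname{div}(s_i)$, where $s_1,\dots,s_h$ is a basis of $H^0(X,mL)$. If $0<\theta'<\delta(X,\Delta)$ and $m$ is sufficiently large and divisible, then $(X,\Delta+\theta'D)$ is klt for every $m$-basis type divisor $D$.

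\smallskip
\noindent\emph{Slopes} \cite{HL,Fl}, \cite[Ch.~6]{La}. On a polarized normal projective variety, slope semistability is preserved by finite pull-backs and by tensor, symmetric and exterior products, modulo torsion. The Harder--Narasimhan filtration restricts to the Harder--Narasimhan filtration on a general complete intersection curve of large degree. On a curve, a vector bundle is ample if and only if $\mu_{\min}>0$. Moreover $\mu_{\min}\geq\lambda$ if and only if, after every finite base change of degree $e$, all line bundle quotients have degree at least $e\lambda$.

\smallskip
\noindent\emph{Volumes} \cite[\S\S2.2, 11.4]{La}, \cite{BDPP}. If $A,B$ are nef $\R$-divisors in dimension $q$, then $\vol(A-B)\geq A^q-qA^{q-1}\cdot B$ (Siu's inequality). If $N$ is big, there are decompositions $N\equiv H_j+E_j$ on smooth models, with $H_j$ ample and $E_j$ effective, such that $H_j^q\to\vol(N)$ and $E_j\cdot H_j^{q-1}\to0$ (Fujita approximation and orthogonality).

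\smallskip
Let now $E$ be a torsion-free sheaf on $\pr^q$, with Harder--Narasimhan filtration $E^{\geq\lambda}$ taken with respect to $\cO(1)$. The \emph{level} of a nonzero section $s$ is
$$\sigma(s):=\max\{\lambda\ |\ s\in H^0(E^{\geq\lambda})\}\geq0.$$
The \emph{average level} $\bar\sigma(E)$ is the mean of $\sigma$ over a basis of $H^0(E)$ adapted to this filtration.

\begin{lemma}\label{lem:count}
Suppose that $h:=h^0(E)>0$, and write $\bar\sigma=\bar\sigma(E)$. Then, for every integer $t>q$,
$$h\leq\frac{\rk E}{q!}\,(\bar\sigma+q+1)^q,\qquad h^0(E(t))\geq h\Big(1+\frac{q(t-q)}{\bar\sigma+q+1}\Big).$$
\end{lemma}

\begin{proof}
Fix a general point $z\in\pr^q$. For a space of sections $U$, let $w(U)$ be the largest possible sum of the vanishing orders at $z$ of the members of a basis. We first show that
\begin{equation}\label{eq:wronskian}
w(H^0(E))\leq\frac q{q+1}\,h\bar\sigma.
\end{equation}
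Choose a basis adapted both to the level and to the order at $z$. The order of a section of level $\lambda$ does not decrease when we pass to its image in $E_\lambda:=E^{\geq\lambda}/E^{>\lambda}$. It is therefore enough to prove $w(U)\leq\frac q{q+1}\lambda\dim U$ for $U\subset H^0(E_\lambda)$.

We work on the locus where $E_\lambda$ is locally free. Let $\cK_k\subset U\otimes\cO$ be the kernel of the map to the $(k-1)$-jets of $E_\lambda$. Then $\cK_k=0$ for $k\gg0$, and $w(U)=\sum_kk\rk(\cK_k/\cK_{k+1})$. The sheaf $\cK_k/\cK_{k+1}$ embeds in $\Sym^k\Omega_{\pr^q}\otimes E_\lambda$, which is semistable of slope $\lambda-k\frac{q+1}q$. Hence
$$0=\deg(U\otimes\cO)\leq\lambda\dim U-\frac{q+1}q\,w(U),$$
and \eqref{eq:wronskian} follows.

Take affine coordinates $u_1,\dots,u_q$ centred at $z$ and a local frame $(e_y)$ of $E$. Order the monomials $u^\alpha e_y$ by $|\alpha|$, then lexicographically in $\alpha$, then by $y$. Let $I_y\subset\N^q$ be the set of $\alpha$ such that $u^\alpha e_y$ is the smallest monomial of some global section. Then
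$$\sum_y|I_y|=h,\qquad\sum_y\sum_{\alpha\in I_y}|\alpha|=w(H^0(E)).$$
Put $x_y=(q!\,|I_y|)^{1/q}$ and $M_j=\frac1{q!}\sum_{I_y\neq\emptyset}x_y^j$, so that $M_q=h$. Let $\Sigma\subset\R^q_{\geq0}$ be the standard simplex and let $\tilde I_y=I_y+[0,1)^q$.

Among the subsets of $\R^q_{\geq0}$ of volume $|I_y|$, the simplex $x_y\Sigma$ minimizes the integral of the sum of the coordinates. Thus
$$\sum_{\alpha\in I_y}(|\alpha|+q)\geq\frac q{q+1}\,\frac{x_y^{q+1}}{q!},$$
and \eqref{eq:wronskian} gives $M_{q+1}\leq h(\bar\sigma+q+1)$. The first assertion now follows from H\"older's inequality $M_q^{q+1}\leq M_{q+1}^qM_0$, since $M_0\leq\rk E/q!$.

Multiplying sections by monomials of degree at most $t$ shows that $h^0(E(t))\geq\sum_y|I_y+(t\Sigma\cap\N^q)|$. The unit cubes based at the points of $I_y+(t\Sigma\cap\N^q)$ cover $\tilde I_y+(t-q)\Sigma$. By the Brunn--Minkowski inequality,
$$h^0(E(t))\geq\frac1{q!}\sum_{I_y\neq\emptyset}(x_y+t-q)^q\geq h+q(t-q)M_{q-1}.$$
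Finally $M_{q-1}\geq M_q^2/M_{q+1}\geq h/(\bar\sigma+q+1)$ by the Cauchy--Schwarz inequality.
\end{proof}

\section{Direct images under Galois coverings}\label{sec:cover}

Let $\pi:X\dashrightarrow Z$ be a dominant rational map such that $\C(Z)$ is algebraically closed in $\C(X)$ and $0<q=\dim Z<n$. Let $\cF$ be the associated foliation.

Choose a smooth model $Z_0\to Z$ and a resolution $X_0\to X$ on which $\pi$ becomes a morphism $X_0\to Z_0$. By flattening, we may assume that every prime divisor $\Gamma\subset X$ either dominates $Z_0$ (it is \emph{horizontal}) or dominates a prime divisor $D\subset Z_0$, with multiplicity $m_\Gamma$ (it is \emph{vertical}). This property survives further blow-ups of $Z_0$. Write
$$V=L^n,\qquad f=L^{n-q}\cdot F>0,$$
where $F$ is a general fibre of $X_0\to Z_0$.

Only finitely many vertical $\Gamma$ have $m_\Gamma>1$ or $a_\Gamma>0$, and we may assume that their images form a simple normal crossing divisor. Kawamata's covering lemma \cite[Theorem 1-1-1]{KMM} gives a finite Galois covering $\tau:Z_1\to Z_0$, with $Z_1$ smooth and group $G$, whose ramification indices along these images are as divisible as we wish. We can thus arrange that, for every vertical $\Gamma$ with image $D$, the ramification index $e_D$ satisfies
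\begin{equation}\label{eq:divisible}
e_D/m_\Gamma\in\N,\qquad a_\Gamma\,e_D/m_\Gamma\in\N.
\end{equation}

Let $X_1$ be a resolution of the main component of $X_0\times_{Z_0}Z_1$, with maps $g:X_1\to X$ of degree $|G|$ and $\pi_1:X_1\to Z_1$. Define $\Delta_1$ by $K_{X_1}+\Delta_1=-g^*L$. We choose $X_1$ so that $\Delta_1$ has simple normal crossing support. The pair $(X_1,\Delta_1)$ is sub-klt, so we can write
$$\Delta_1=\Theta-P,\qquad P:=\lceil-\Delta_1\rceil\geq0,\qquad\Theta\geq0,\quad\lfloor\Theta\rfloor=0.$$
The integral divisor $M:=P-K_{X_1}$ satisfies $M\sim_\Q g^*L+\Theta$. Our basic object is the nonzero torsion-free sheaf
$$\cV:=\pi_{1*}\cO(K_{X_1/Z_1}+M)=\pi_{1*}\cO(P)\otimes\omega_{Z_1}^{-1}.$$
By Kawamata--Viehweg vanishing, the corresponding higher direct images are zero.

\begin{lemma}\label{lem:local}
Let $\Gamma_1\subset X_1$ be a prime divisor such that $\Gamma=g(\Gamma_1)$ is a divisor. At a general point of $\Gamma_1$ the map $\pi_1$ is smooth, and $dg$ identifies $T_{X_1/Z_1}$ with $g^*\cF$. Moreover:
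\begin{enumerate}
\item If $\Gamma$ is horizontal, then $g$ is unramified along $\Gamma_1$, and the coefficients of $\Gamma_1$ in $P$ and $\Theta$ are $0$ and $a_\Gamma$.
\item If $\Gamma$ is vertical with image $D$, then $\pi_1(\Gamma_1)$ is a divisor over $D$, and the coefficients of $\Gamma_1$ in $P$ and $\Theta$ are $e_D(1-a_\Gamma)/m_\Gamma-1$ and $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The horizontal case follows from generic smoothness. In the vertical case, there are local coordinates at general points in which
$$\pi(x,z',y)=(x^{m_\Gamma},z'),\qquad\tau(w,z')=(w^{e_D},z').$$
By \eqref{eq:divisible}, $X_1$ has coordinates $(w,z',y)$ in which $\pi_1$ is the projection and $g$ is given by $x=w^{e_D/m_\Gamma}$. Both relative tangent sheaves are generated by the fields $\partial/\partial y_i$. The log discrepancy of $\Gamma_1$ is $e_D(1-a_\Gamma)/m_\Gamma$, which is an integer by \eqref{eq:divisible}.
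\end{proof}

We shall restrict $\cV$ to curves which may pass through points where $\pi_1$ is not flat. The next lemma, a variant of a base change result of Viehweg \cite{Vi}, allows this.

\begin{lemma}\label{lem:basechange}
Let $C$ be a smooth projective curve, and let $\gamma:C\to Z_1$ be a morphism whose image meets the open set over which $\pi_1$ is smooth. Let $Y$ be a smooth projective variety with a morphism to $X_1\times_{Z_1}C$ that is an isomorphism over a dense open subset of $C$, and let $r:Y\to C$ be the projection. Then there is a map $r_*\cO(K_{Y/C}+M)\to\gamma^*\cV$ which is the base change isomorphism at the generic point.
\end{lemma}

\begin{proof}
The graph of $\pi_1$ is regularly embedded in $X_1\times Z_1$, with normal bundle $\pi_1^*T_{Z_1}$. Let $\cK$ be the derived pull-back of its structure sheaf to $X_1\times C$. This complex is perfect, and $\cK^\vee\cong\cK\otimes\pi_1^*\omega_{Z_1}^{-1}[-q]$.

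The morphism $j:Y\to X_1\times C$ induces a map $\cK\to Rj_*\cO_Y$, which is an isomorphism over the generic point of $C$. By Grothendieck duality its dual is a map
$$Rj_*\omega_{Y/C}\to\cK\otimes\omega_{X_1/Z_1}.$$
Twist by $M$ and push forward to $C$. By base change for the flat projection $X_1\times Z_1\to Z_1$, and by the vanishing of the higher direct images, the target becomes $L\gamma^*\cV$. Now take cohomology sheaves in degree zero.
\end{proof}

Let $Z'$ be a smooth model dominating $Z_0$ and let $H$ be an ample $\Q$-divisor on $Z'$. Let $Z_1'$ be the normalization of $Z'$ in $\C(Z_1)$, polarized by the pull-back of $H$. Let $\cV'$ be the pull-back of $\cV$ to $Z_1'$, modulo torsion. We set
$$\mu_H:=\frac1{|G|}\,\mu_{\max}(\cV'),\qquad\beta(H):=H\cdot L^{n-1},$$
where the last number is computed on a model of $X$ that maps to $Z'$. The following estimate is the core of the paper.

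\begin{proposition}\label{prop:main}
We have $\mu_H>0$, and
\begin{align}
\binom nq f\,\mu_H^q&\geq\theta^q\,V\,(H^q)^{q-1},\label{eq:mainvol}\\
\beta(H)\,\mu_H&\geq\theta\,\frac qn\,V\,H^q.\label{eq:mainslope}
\end{align}
\end{proposition}

\begin{proof}
Both inequalities are homogeneous in $H$. We may therefore assume that $H$ is the pull-back of $\cO(1)$ under a finite morphism $Z'\to\pr^q$. Let $X'$ be a resolution of the main component of $X_0\times_{Z_0}Z'$, which is an isomorphism over a dense open subset of $Z'$. For $m$ divisible, let $E_m$ be the direct image of $\cO_{X'}(mL)$ on $\pr^q$, and put $\bar\sigma_m=\bar\sigma(E_m)$. We claim that, for $0<\theta'<\theta$ and $m$ sufficiently large and divisible,
\begin{equation}\label{eq:claim}
\theta'\,H^q\,\frac{\bar\sigma_m}m\leq\mu_H.
\end{equation}

Assume this for the moment, and pass to a subsequence along which $\bar\sigma_m/m$ has a limit $s$. Then $\theta sH^q\leq\mu_H$. Since $L$ and $H$ are nef,
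$$h^0(E_m(\ep m))\sim\frac{(L+\ep H)^n}{n!}\,m^n,\qquad\rk E_m\sim\frac{fH^q}{(n-q)!}\,m^{n-q}$$
for every rational $\ep\geq0$. Lemma \ref{lem:count} gives in the limit
$$V\leq\binom nq fH^qs^q,\qquad(L+\ep H)^n\geq V\Big(1+\frac{q\ep}s\Big).$$
The first inequality shows that $s>0$ and implies \eqref{eq:mainvol}. Letting $\ep\to0$ in the second gives $n\beta(H)\geq qV/s$, which implies \eqref{eq:mainslope}. It remains to prove \eqref{eq:claim}.

\smallskip
\emph{Step 1: restriction to a curve.} Let $s_1,\dots,s_h$ be a basis of $H^0(E_m)=H^0(X,mL)$ adapted to the level, and let $D_0$ be its basis type divisor. Then $(X_1,\Delta_1+\theta'g^*D_0)$ is sub-klt, and so is its restriction to a general fibre of $\pi_1$.

Let $C\subset Z_1'$ be a general complete intersection of $q-1$ members of $|kH|$, with $k\gg0$, and let $d=H\cdot C=k^{q-1}|G|H^q$. By the restriction theorem,
$$\mu_{\max}(\cV'|_C)=k^{q-1}|G|\,\mu_H,$$
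and the bundle $\cB:=\bigotimes_iE_m^{\geq\sigma(s_i)}|_C$ satisfies $\mu_{\min}(\cB)\geq dh\bar\sigma_m$. Choose $r:Y\to C$ as in Lemma \ref{lem:basechange} for the map $C\to Z_1$, in such a way that $Y$ also maps to $X'$. Let $\Phi$ be a fibre of $r$.

\smallskip
\emph{Step 2: a divisor on $Y$.} Fix a rational number $\lambda<d\bar\sigma_m/m$ and a point $c\in C$. For $j$ large and divisible, the bundle $\Sym^j\cB\otimes\cO_C(-jmh\lambda c)$ is globally generated. Multiplication of sections then gives a linear system in the class $jmh(L-\lambda\Phi)$ on $Y$. Over the generic point of $C$, its base ideal contains $(s_1\cdots s_h)^j$.

Let $D\equiv L-\lambda\Phi$ be a general member of this system divided by $jmh$, and let $\cJ$ be the multiplier ideal of $(Y,\Theta+\theta'D)$. As $\theta'/jmh<1$, Bertini's theorem shows that $\cJ$ can be computed from the base ideal. Over the generic point of $C$ we thus have
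$$\cJ\supset\cJ(Y,\Theta+\theta'D_0)\supset\cO(-P),$$
where the second inclusion is the sub-klt property from Step 1. On the generic fibre $K_{Y/C}+M\sim P$. It follows that
$$\cS:=r_*\big(\cO(K_{Y/C}+M)\otimes\cJ\big)\neq0.$$
By Lemma \ref{lem:basechange}, $\cS$ maps injectively to $\cV'|_C$. Let $\bar\cS$ be the saturation of its image.

\smallskip
\emph{Step 3: vanishing.} Let $A$ be a divisor on $C$ with $\deg A>-\theta'\lambda$. The class
$$M+r^*A-(\Theta+\theta'D)\equiv(1-\theta')L+(\deg A+\theta'\lambda)\Phi$$
is nef and big, because $L$ is nef and $f>0$. Nadel vanishing and the Leray spectral sequence give $H^1(C,\cS\otimes\omega_C(A))=0$. By Serre duality, $\cS$ has no nonzero map to a line bundle of degree less than $\theta'\lambda$.

Now let $\tilde C\to C$ be finite of degree $e$. We repeat the argument on a resolution of $Y\times_C\tilde C$ which leaves the generic fibre unchanged, using the pull-backs of $M$, $\Theta$ and $D$. By Lemma \ref{lem:basechange}, the resulting sheaf maps to the pull-back of $\bar\cS$, isomorphically at the generic point. Hence every line bundle quotient of that pull-back has degree at least $e\theta'\lambda$. We conclude that
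$$\theta'\lambda\leq\mu_{\min}(\bar\cS)\leq\mu_{\max}(\cV'|_C)=k^{q-1}|G|\,\mu_H.$$
Letting $\lambda\to d\bar\sigma_m/m$ proves \eqref{eq:claim}.
\end{proof}

We shall also use the following averaging operation. A $\Q$-Cartier divisor $D$ on a model of $Z_1$ can be pulled back to a $G$-equivariant model $W$. There the average of its conjugates is the pull-back of a $\Q$-Cartier divisor $D^\natural$ on $W/G$, which is a model of $Z$. If $D$ is nef, then so is $D^\natural$. Since $L$ and $H$ are $G$-invariant,
\begin{equation}\label{eq:average}
\frac{D\cdot H^{q-1}}{|G|}=D^\natural\cdot H^{q-1},\qquad\frac{D\cdot(g^*L)^{n-1}}{|G|}=\beta(D^\natural).
\end{equation}

\section{Proof of Theorem \ref{thm:volume}}\label{sec:volume}

Now $\pi$ is a morphism. By Lemma \ref{lem:local}(1), the restriction of $P$ to a general fibre of $\pi_1$ is effective and exceptional over the corresponding fibre of $\pi$, which is normal. Hence $\pi_{1*}\cO(P)$ is a subsheaf of rank one of the constant sheaf $\C(Z_1)$. Write its reflexive hull as $\cO(U)$, and set
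$$N:=(U-K_{Z_1})^\natural=\frac1{|G|}\,\tau_*(U-K_{Z_1}).$$
This is a $\Q$-divisor on $Z_0$.

Let $D\subset Z_0$ be the strict transform of a prime divisor of $Z$, and let $D_1\subset Z_1$ be a prime divisor over it. Choose $\Gamma$ attaining the maximum in the definition of $b_D$. As $G$ acts transitively on the divisors over $D$, some prime divisor $\Gamma_1\subset X_1$ dominates both $\Gamma$ and $D_1$. By Lemma \ref{lem:local}, the coefficient of $D_1$ in $U$ is at most $e_D(1-b_D)-1$. Its coefficient in $K_{Z_1}-\tau^*K_{Z_0}$ is $e_D-1$. Therefore the push-forward of $N$ to $Z$ is at most $-K_Z-B_Z$, and
$$\vol(N)\leq\vol(-K_Z-B_Z).$$

Since $\cV\subset\cO(U-K_{Z_1})$, formula \eqref{eq:average} gives $\mu_H\leq N\cdot H^{q-1}$. Put $v=\theta^qV/\big(\binom nqf\big)$. By \eqref{eq:mainvol},
\begin{equation}\label{eq:dual}
N\cdot H^{q-1}\geq v^{1/q}\,(H^q)^{(q-1)/q}
\end{equation}
for every ample $H$ on every smooth model dominating $Z_0$. We have to show that $\vol(N)\geq v$.

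Fix an ample divisor $A$ on $Z_0$, and let $t\geq0$ be such that $N_t=N+tA$ is big. Inequality \eqref{eq:dual} also holds with $N_t$ in place of $N$. Apply it to Fujita approximations $H_j$ of $N_t$. By orthogonality, both $H_j^q$ and $N_t\cdot H_j^{q-1}$ tend to $\vol(N_t)$, so $\vol(N_t)\geq v$.

Thus the continuous function $t\mapsto\vol(N_t)$ on $[0,\infty)$ takes no value in $(0,v)$. It is positive for large $t$, and hence it is at least $v$ everywhere. Taking $t=0$ completes the proof. \qed

\section{Proof of Theorem \ref{thm:slope}}\label{sec:slope}

We apply Section \ref{sec:cover} to the rational map defined by the field of first integrals of $\cF$, and write
$$\nu:=(L+K_\cF+\Delta^h)\cdot L^{n-1}.$$
Because of the base points of $\pi$, the sheaf $\cV$ may have large rank. We first bound the slopes of its subsheaves along curves coming from $X$. We then choose $H$ so that $H^{q-1}$ almost represents the class of those curves.

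Choose a model $Z_1^\flat\to Z_1$ on which the pull-back of $\cV$, modulo torsion, is a vector bundle $\cV^\flat$. Fix an ample divisor $A$ on $Z_1^\flat$ such that $(\cV^\flat)^\vee\otimes\cO(A)$ is globally generated.

\begin{lemma}\label{lem:leaves}
Let $W$ be a model dominating $Z_1^\flat$, and let $\cS$ be a subbundle of the pull-back of $\cV^\flat$ to $W$. Then $\beta(c_1(\cS)^\natural)\leq\nu\rk\cS$.
\end{lemma}

\begin{proof}
Let $C\subset X$ be a general complete intersection of $n-1$ members of $|kL|$, with $k\gg0$, and let $C_1=g^{-1}(C)$. The curve $C$ avoids any given subset of codimension two. By Lemma \ref{lem:local}, the map $\pi_1$ is therefore smooth along $C_1$, with $T_{X_1/Z_1}=g^*\cF$ and $\Theta=g^*\Delta^h$ near $C_1$. For the same reason, $\pi_1(C_1)$ lies in the locus where $\cV$ is locally free and $W\to Z_1$ is an isomorphism.

The line bundle $\mathcal N=\cO(K_{X_1/Z_1}+M)$ thus has degree $k^{n-1}|G|\nu$ on $C_1$. Filter $\pi_1^*\cV|_{C_1}$ by the kernels of the maps to the jets of $\mathcal N$ along the fibres of $\pi_1$. A general fibre is irreducible, so this filtration ends with zero. Its graded pieces embed in the bundles $\Sym^i(g^*\cF^\vee)\otimes\mathcal N|_{C_1}$.

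Since $\mu_{\min}(\cF|_C)\geq0$, each of these bundles has maximal slope at most $\deg\mathcal N|_{C_1}$. The same then holds for $\pi_1^*\cV|_{C_1}$. Apply this to the subbundle given by $\cS$, and use \eqref{eq:average}.
\end{proof}

Define
$$\kappa:=\inf_H\frac{\beta(H)}{(H^q)^{1/q}},$$
where $H$ runs over the ample $\Q$-divisors on smooth models dominating $Z_0$. The Khovanskii--Teissier inequalities give $\beta(H)\geq(fH^q)^{1/q}V^{(q-1)/q}$, so $\kappa>0$. Since $\beta$ is nonnegative on effective divisors, Fujita approximation shows that
\begin{equation}\label{eq:kappa}
\beta(D)\geq\kappa\vol(D)^{1/q}
\end{equation}
for every big $\R$-Cartier divisor $D$ on a model of $Z$.

Given a small $\ep>0$, choose $H$ on $Z'$, a real multiple of an ample $\Q$-divisor, with
$$H^q=1,\qquad\beta(H)\leq(1+\ep)\kappa.$$
We may take $Z'$ to dominate any given model, because the pull-back of $H$ is a limit of ample classes. In particular we may assume that $Z_1'$ dominates $Z_1^\flat$. Below, the implied constants do not depend on $\ep$, $Z'$ or $H$.

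\begin{lemma}\label{lem:extremal}
Let $D$ be a nef $\Q$-Cartier divisor on a model of $Z$, and let $x=D\cdot H^{q-1}$. Fix $c>0$. If $\ep$ is small in terms of $c$, then:
\begin{enumerate}
\item if $\beta(D)\leq c$, then $\kappa x\leq\beta(D)+O_c(\sqrt\ep)$;
\item if $x\leq c$, then $\beta(D)\leq\kappa x+O_c(\sqrt\ep)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $t=\sqrt\ep$. Applying \eqref{eq:kappa} to $H+tD$ gives
$$1+qtx\leq\big(1+t^2+t\beta(D)/\kappa\big)^q=1+qt\beta(D)/\kappa+O_c(t^2),$$
which is (1). For (2), Siu's inequality gives $\vol(H-tD)\geq1-qtx>0$. By \eqref{eq:kappa},
$$(1+t^2)\kappa-t\beta(D)\geq\kappa(1-qtx)^{1/q}=\kappa\big(1-tx+O_c(t^2)\big).\qedhere$$
\end{proof}

We can now finish the proof. Take the maximal destabilizing subsheaf of $\cV'$, and let $\ell\leq\rk\cV$ be its rank. On a model $W$ dominating $Z_1'$ it extends to a subbundle $\cS$ of the pull-back of $\cV^\flat$. The divisor $Q=\ell A-c_1(\cS)$ is base point free, by the choice of $A$. By \eqref{eq:average},
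$$\ell\mu_H=\ell A^\natural\cdot H^{q-1}-Q^\natural\cdot H^{q-1}.$$
Lemma \ref{lem:extremal}(1) bounds $A^\natural\cdot H^{q-1}$ independently of $\ep$. Since $\mu_H>0$, the number $Q^\natural\cdot H^{q-1}$ is bounded as well, and Lemma \ref{lem:extremal}(2) applies to $Q^\natural$. Together with Lemma \ref{lem:leaves}, this gives
$$\kappa\ell\mu_H\leq\ell\beta(A^\natural)-\beta(Q^\natural)+O(\sqrt\ep)\leq\ell\nu+O(\sqrt\ep).$$
Finally, by \eqref{eq:mainslope},
$$\theta\,\frac qn\,V\leq\beta(H)\mu_H\leq(1+\ep)\big(\nu+O(\sqrt\ep)\big).$$
Letting $\ep\to0$ proves Theorem \ref{thm:slope}. \qed

\section{Applications and Examples}\label{sec:examples}

\subsection{The tangent sheaf}
We prove Corollary \ref{cor:semistable}(1), which for $\Delta=0$ is the semistability of $T_X$. Let $\cG$ be the maximal destabilizing subsheaf of $T:=T_X(-\log\operatorname{Supp}\Delta)$, and suppose that $\mu(\cG)>L^n/n$. Since $c_1(T)\cdot L^{n-1}\leq L^n$, the rank $p$ of $\cG$ is less than $n$.

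The Lie bracket induces an $\cO_X$-linear map $\bigwedge^2\cG\to T/\cG$. It vanishes, because $2\mu(\cG)>\mu_{\max}(T/\cG)$. Hence the saturation $\cF$ of $\cG$ in $T_X$ is a foliation, and $\mu_{\min}(\cF)\geq\mu(\cG)>0$. A general complete intersection curve of large degree lies in the locus where $X$ and $\cF$ are regular, and $\cF$ is ample on it. By the theorem of Bogomolov--McQuillan \cite{BM} (see \cite[Theorem 1]{KST}), the leaves meeting such a curve are algebraic. So $\cF$ is algebraically integrable.

For each component $\Gamma$ of $\Delta^h$, the natural map from $\cF$ to the normal sheaf of $\Gamma$ is nonzero, while it vanishes on $\cG$. Therefore $c_1(\cG)\cdot L^{n-1}\leq(-K_\cF-\Delta^h)\cdot L^{n-1}$. By Theorem \ref{thm:slope} with $\theta=1$, the right-hand side is at most $\frac pnL^n$. This is a contradiction. \qed

\subsection{The canonical extension}
We use the following algebraic result \cite[Proposition 5.3]{LX}, \cite[Proposition 2.11]{LZ}. Let $(Y,\Delta_Y)$ be a K-semistable log Fano pair of dimension $k$, with $-(K_Y+\Delta_Y)\sim_\Q rA$ for an ample Cartier divisor $A$ and $0<r\leq k+1$. Then the projective cone over $(Y,A)$ is a K-semistable log Fano pair, if its boundary is the cone over $\Delta_Y$ plus $1-\frac r{k+1}$ times the divisor at infinity.

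Let $X$ be a K-semistable Fano variety, and choose a very ample divisor $A$ with $-K_X\sim_\Q a(n+1)A$ and $0<a<1$. Put $R=\bigoplus_iH^0(X,iA)$. Applying the result above $j\geq1$ times, we see that
$$J=\operatorname{Proj}R[z_1,\dots,z_j],\qquad\Delta_J=(1-a)\sum_i\{z_i=0\},$$
is K-semistable of dimension $n+j$. We also have $-(K_J+\Delta_J)\sim_\Q a(n+j+1)A_J$, where $A_J=\cO_J(1)$.

Outside a subset of codimension at least two, $J$ is a vector bundle $\varpi:J^\circ\to X_{\rm reg}$. The sheaf $\cE^\vee$ is isomorphic to the Atiyah algebra of $A$, that is, to the sheaf of $\C^*$-invariant vector fields on the punctured affine cone $\operatorname{Spec}R\setminus\{0\}$. Extending such fields so that they annihilate every $z_i$ gives a map
$$\varpi^*\cE^\vee\to T_{J^\circ}(-\log\operatorname{Supp}\Delta_J).$$
It is injective, because the Euler field of $R[z_1,\dots,z_j]$ does not annihilate the $z_i$.

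Taking cones preserves degrees. Hence Corollary \ref{cor:semistable}(1), applied to $(J,\Delta_J)$, shows that every nonzero subsheaf $\cG\subset\cE^\vee$ satisfies
$$\frac{c_1(\cG)\cdot A^{n-1}}{\rk\cG}\leq\frac{a(n+j+1)}{n+j}\,A^n.$$
As $j\to\infty$, the right-hand side tends to $aA^n$, which is the slope of $\cE^\vee$ with respect to $A$. Thus $\cE^\vee$ and $\cE$ are semistable, and the proof of Corollary \ref{cor:semistable} is complete. \qed

\subsection{Examples}
\begin{enumerate}
\item A product of K-semistable pairs $(F,\Delta_F)$ and $(Z,\Delta_Z)$ is K-semistable \cite{Zh}. For the projection to $Z$ we have $B_Z=\Delta_Z$, and both Theorem \ref{thm:volume} and Theorem \ref{thm:slope} are equalities.

\item A K-semistable Fano threefold fibred in conics over a del Pezzo surface of degree $d$ has volume at most $6d$. The hypothesis cannot be dropped. The blow-up of $\pr^3$ at a point has volume $56>54$, and $\pr_{\pr^1\times\pr^1}(\cO\oplus\cO(1,1))$ has volume $52>48$.

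\item Let $E$ be a vector bundle of rank $r\geq2$ on a Fano manifold $Z$ of dimension $q$, and suppose that $X=\pr(E)$ is Fano and K-semistable. Twist $E$ by a $\Q$-divisor so that $c_1(E)=c_1(Z)$. Then $-K_X=r\xi$, where $\xi$ is the tautological class. Writing $s_q(E)=\xi^{q+r-1}$ for the top Segre number, Theorem \ref{thm:volume} becomes
$$s_q(E)\leq\binom{q+r-1}q\Big(\frac{c_1(E)}r\Big)^q.$$
For $q=2$ we have $s_2=c_1^2-c_2$, and this is Bogomolov's inequality $2rc_2(E)\geq(r-1)c_1(E)^2$. For $q\geq3$ it constrains the higher Chern classes of $E$.
\end{enumerate}

\end{document}
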